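\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\supp}{supp}

\title[Pseudo-Anosov cores in every dimension]{Pseudo-Anosov cores of quasigeodesic flows\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a quasigeodesic flow on a closed negatively curved manifold of any dimension shadows a canonical finitely presented flow, which serves as its pseudo-Anosov representative. The construction also applies to subflows of the geodesic flow that carry the fundamental class and are disjoint from their reversal. Such subflows exist over closed hyperbolic manifolds of every odd dimension, and in dimension three the minimal ones are exactly the pseudo-Anosov flows without perfect fits.
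\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\geq 2$ and sectional curvature at most $-1$. A flow $\Phi$ on $M$ is \emph{quasigeodesic} if its orbits lift to quasigeodesics with uniform constants. Straightening the orbits produces a \emph{subflow} $Y_\Phi\subset T^1M$, meaning a closed set invariant under the geodesic flow. A perturbation of $\Phi$ can change this set. One would like to find the part of it that cannot be changed, and to show that this part is governed by finitely many data.

For hyperbolic $3$-manifolds the answer is a pseudo-Anosov flow:
\begin{itemize}
\item When $\Phi$ is a suspension, this is Thurston's classification of surface homeomorphisms \cite{Thurston} together with Handel's shadowing theorem \cite{Handel}.
\item Frankel and Landry \cite{FL} settled a conjecture of Calegari by showing that every quasigeodesic flow has a closed invariant set that is orbit semiconjugate onto a pseudo-Anosov flow.
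\item Calegari and Loukidou \cite{CL2}, using work of Kim and Calegari--Zung, matched the pseudo-Anosov flows without perfect fits with the components of the space of uniform quasimorphisms.
\end{itemize}

These arguments use the topology of the plane and the circle, which has no counterpart when $n>3$. Higher-dimensional examples have nevertheless begun to appear. There are fibered hyperbolic manifolds of finite volume in dimensions $5$ and $7$ \cite{IMM,Guo}, and Martelli found a pseudo-Anosov monodromy in dimension $4$ by an explicit construction \cite{Martelli}. In every odd dimension there are closed hyperbolic manifolds that fiber in a homological sense \cite{Fisher}.

We construct a substitute for the pseudo-Anosov representative in all dimensions. Following Fried \cite{Fried}, call a subflow of the geodesic flow \emph{finitely presented} if it is a factor of a suspension of a shift of finite type. Subflows are automatically expansive. Fried's class is a common generalization of hyperbolic basic sets and pseudo-Anosov systems.

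\begin{theorem}[Main Theorem]\label{thm:main}
To each quasigeodesic flow $\Phi$ on $M$ one can associate
\begin{enumerate}
\item a finitely presented subflow $X(\Phi)\subset T^1M$, of topological entropy at least $(n-1)/2$,
\item a closed $\Phi$-invariant set $M_X\subset M$, and
\item a continuous surjection $M_X\to X(\Phi)$ that carries orbits onto orbits and whose projection to $M$ is homotopic to the inclusion.
\end{enumerate}
The subflow $X(\Phi)$ does not change when $\Phi$ is deformed through quasigeodesic flows. If $M$ is a hyperbolic $3$-manifold and $\Phi$ is pseudo-Anosov, then $X(\Phi)=Y_\Phi$.
\end{theorem}

We call $X(\Phi)$ the \emph{core} of $\Phi$. Its construction is homological, and it does not really need a flow on $M$. Fix a field $k$. A subflow $Y$ is \emph{essential} if $H_n(U;k)\to H_n(M;k)$ is onto for every neighborhood $U$ of $Y$. It is \emph{one-way} if $Y\cap -Y=\emptyset$.

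\begin{theorem}\label{thm:sets}
To each essential one-way subflow $Y$ one can associate a subflow $X(Y)\subset Y$ with the following properties.
\begin{enumerate}
\item Its entropy is at least $(n-1)/2$, and it is finitely presented if $k$ is finite.
\item For any two such subflows, either $X(Y)=X(Y')$ or $X(Y)$ meets $-X(Y')$.
\item If $M$ is a hyperbolic $3$-manifold, then $X(Y)=Y_\Psi$ for a pseudo-Anosov flow $\Psi$ on $M$ without perfect fits. The sets $Y_\Psi$ of such flows are exactly the essential one-way subflows that are minimal under inclusion.
\end{enumerate}
\end{theorem}

Thus in dimension three a single homological condition on a set of geodesics forces a pseudo-Anosov flow. The set need not be a manifold or come from a flow on $M$. It may come, for instance, from a flow on another manifold that maps to $M$ with nonzero degree.

\begin{theorem}\label{thm:odd}
Let $M$ be a closed hyperbolic manifold of odd dimension whose fundamental group is virtually special. Then some finite cover of $M$ has a one-way subflow that is essential over $\F_p$, for each sufficiently large prime $p$. In particular, finitely presented cores exist over closed hyperbolic manifolds of every odd dimension $n\geq3$.
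\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} does not replace \cite{FL} in dimension three, because we do not show that the core is the image of a pseudo-Anosov flow on $M$ in general. When $Y_\Phi$ is one-way, the two constructions give the same geodesics (Remark~\ref{rem:FL}). We know no quasigeodesic flow on a closed manifold of constant negative curvature and dimension greater than three. Our higher-dimensional examples are those of Theorem~\ref{thm:odd}, which rests on Fisher's theorem \cite{Fisher}. Part (3) of Theorem~\ref{thm:sets} uses \cite{CL2}.
\end{remark}

\begin{remark}
The one-way hypothesis is necessary in Theorem~\ref{thm:sets}(3). The whole unit tangent bundle of a $3$-manifold is essential, while the Weeks manifold has no pseudo-Anosov flow \cite{CD}.
\end{remark}

\begin{remark}
Pushing chains by a chain map homotopic to the identity is the basic device of Bieri--Renz and Sikorav \cite{BR,Sikorav}. Heuer and Kielak extended it to quasimorphisms \cite{HK}, and Heim and Thomas study quasimorphisms together with Poincar\'e duality \cite{HT}. The sets $Y_\Psi$ are used as invariant sets of the geodesic flow in \cite{FL,CL2,FMP}.
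\end{remark}

\subsection{Outline}
Flowing each simplex of $\tM$ forward forever defines an infinite matrix $K$ with $\partial K+K\partial=1$, which we call a contraction. Its nonzero entries join points of a common orbit. We say that a geodesic belongs to the core if it is followed by the entries of \emph{every} contraction that can be composed with $K$ without backtracking. This definition is insensitive to perturbations, but it is not clear that any geodesic satisfies it.

Part~\ref{part:cores} studies this notion without reference to flows. The key step is in Section~\ref{sec:pruning}. Each geodesic outside the core is avoided by some contraction, and we combine all of these into one equivariant contraction whose entries spend nearly all their time near the core. This works because the error terms are products of contractions, and a product of more than $n$ contractions is zero. The entropy bound follows in Section~\ref{sec:entropy}. In Section~\ref{sec:fp} we show that membership in the core is decided by products of finitely many finite matrices.

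Part~\ref{part:apps} constructs contractions from flows and from essential subflows, and identifies the core in dimension three.

\section{Geometric background}

Write $\Gamma=\pi_1(M)$, let $\pi\colon T^1M\to M$ be the projection, and let $g_t$ be the geodesic flow. Geodesics and segments are oriented. Gromov products in $\tM$ satisfy
\begin{equation}\label{eq:hyp}
(x|z)_y\geq \min\{(x|w)_y,(w|z)_y\}-1.
\end{equation}
A \emph{pair} is a point $(x,y)\in\tM\times\tM$, and its \emph{length} is $d(x,y)$. The distance between two pairs is the larger of the two coordinate distances.

A tuple $(z_0,\dots,z_j)$ is \emph{$R$-aligned} if $\sum d(z_i,z_{i+1})\leq d(z_0,z_j)+R$. Its subtuples are then $R$-aligned, and its points lie within $R+2$ of $[z_0,z_j]$. A pair $(x,y)$ \emph{passes} the segment $[p,q]$ if $(x,p,q,y)$ is $1$-aligned. It then passes every subsegment.

\begin{lemma}\label{lem:geom}\leavevmode
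\begin{enumerate}[label=(\alph*)]
\item Given $R$ and $\epsilon>0$ there is $c$ with the following property. If $(x,p,q,y)$ is $R$-aligned and $\sigma\subset[p,q]$ is at distance at least $c$ from $p$ and $q$, then $(x,y)$ passes $\sigma$, and $\sigma$ is $\epsilon$-close in $T^1\tM$ to a subsegment of $[x,y]$.
\item If $(\dots,p,q)$ is $R$-aligned, $(p,q,\dots)$ is $R'$-aligned, and $d(p,q)>R+R'+2$, then the combined tuple $(\dots,p,q,\dots)$ is $(R+R'+2)$-aligned.
\item Given $R$ there are $\theta_0$ and $R_0$ with the following property. Suppose that consecutive triples in a sequence are $R$-aligned, and that all steps except perhaps the first and last have length at least $\theta_0$. Then any four terms, taken in order, are $R_0$-aligned.
\end{enumerate}
\end{lemma}

These facts are standard. Item (a) is the exponential convergence of geodesics, (b) is the four-point form of \eqref{eq:hyp}, and (c) is the local-to-global principle. See \cite{BH,CDP}, also for the Morse lemma.

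\part{Cores}\label{part:cores}

\section{Tame sets and contractions}

\subsection{Tame sets}
Let $\Omega$ be a $\Gamma$-invariant set of pairs that contains the diagonal. A \emph{$\delta$-chain} in $\Omega$ is a sequence of \emph{links} $(x_i,y_i)\in\Omega$ with $d(y_i,x_{i+1})\leq\delta$.

\begin{definition}
The set $\Omega$ is \emph{$(\delta,m)$-tame} if there is $R$ such that $(x_1,y_1,\dots,x_j,y_j)$ is $R$-aligned for every $\delta$-chain with $j\leq m$ links. We always take $m\geq2$ even.
\end{definition}

Backtracking between two pairs depends only on how they begin and end, and this allows us to enlarge a tame set. A \emph{short chain} from $x$ to $y$ is a $\delta$-chain of at most two links that starts within $\delta/4$ of $x$ and ends within $\delta/4$ of $y$. For a large constant $r$, let $\Omega^+$ consist of the pairs $(x,y)$ such that either
\begin{itemize}
\item there is a short chain from $x$ to $y$, or
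\item there are short chains from $x$ to some $p$, and from some $q$ to $y$, with $(p|y)_x\geq r$ and $(q|x)_y\geq r$.
\end{itemize}

\begin{lemma}\label{lem:plus}
If $\Omega$ is $(\delta,m)$-tame and $r$ is large enough, then $\Omega^+$ is $(\delta/2,m/2)$-tame.
\end{lemma}
\begin{proof}
Consider a $\delta/2$-chain of at most $m/2$ links in $\Omega^+$. Call the links of the second kind \emph{long}. They have length at least $r$. Let $(x,y)$ and $(x',y')$ be successive long links, with auxiliary points $p,q$ and $p',q'$. The short chains between $q$ and $p'$ join to form a $\delta$-chain in $\Omega$ with at most $m$ links. Hence $(q,y,\dots,x',p')$ is $R_1$-aligned, where the dots are the endpoints of the intermediate links and $R_1$ does not depend on $r$.

If $r>R_1+4$, then by \eqref{eq:hyp} we may replace $q$ by $x$, and $p'$ by $y'$, at a cost of $2$ each. So $(x,y,\dots,x',y')$ is $(R_1+4)$-aligned. The same holds for the portions before the first long link and after the last. These tuples overlap in long links, and Lemma~\ref{lem:geom}(b) combines them as soon as $r>m(R_1+6)$.
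\end{proof}

We always choose $r$ as in this lemma.

\begin{lemma}\label{lem:long}
If $\Omega$ is $(\delta,m)$-tame, there are $\theta_0$ and $R_0$ with the following property. Take a $\delta$-chain with any number of links, all but the first and last of length at least $\theta_0$. Then any four of its points, in order, are $R_0$-aligned, and every pair within $\delta/4$ of its pair of endpoints lies in $\Omega^+$.
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lem:geom}(c). The second is trivial for at most two links. Otherwise use the first two links and the last two links as short chains. The Gromov products in question are at least $\theta_0$ minus a constant, and we may increase $\theta_0$ while keeping $R_0$.
\end{proof}

\subsection{Contractions}
Fix a smooth triangulation of $M$ whose lifted simplices have diameter at most $\rho$. When measuring distances we identify a simplex of $\tM$ with its barycenter.

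An \emph{operator} of degree $j$ is a matrix $A(e',e)\in k$, indexed by simplices of $\tM$ with $\dim e'=\dim e+j$. Its \emph{support} is the set of pairs $(e,e')$ with $A(e',e)\neq0$. The simplicial boundary $\partial$ is an operator of degree $-1$. We set
\[ DA=\partial A-(-1)^jA\partial . \]
Then $D^2=0$, and $DA$ is supported within $\rho$ of $\supp A$.

We multiply operators in two situations. Either all but one of the factors are supported on pairs of bounded length, or the sequences of simplices that contribute to an entry are confined to a bounded set by tameness, even after a factor $\partial$ is inserted. In both cases all sums are finite, so associativity and the Leibniz rule hold.

A \emph{contraction} is an operator $K$ of degree $1$ with $DK=1$. It need not be $\Gamma$-equivariant. Given a contraction $K$ and $s>2\rho$, let $H_s$ be obtained by keeping only the entries of length at most $s$, and put
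\begin{equation}\label{eq:trunc}
f_s=1-DH_s=D(K-H_s).
\end{equation}
This is a chain map. It is supported within $\rho$ of $\supp K$, on pairs whose length is within $2\rho$ of $s$.

An operator \emph{avoids} a segment $\sigma$ if no pair in its support passes $\sigma$. An \emph{extension} of $\sigma$ is a segment that contains it. Lemma~\ref{lem:geom}(a) gives:
\begin{equation}\label{eq:ext}
\parbox{.86\textwidth}{If $A$ avoids $\sigma$, and $A'$ is supported within bounded distance of the union of $\supp A$ and the diagonal, then $A'$ avoids an extension of $\sigma$.}
\end{equation}
The \emph{limit set} $Y(K)$ of an equivariant contraction is the subflow formed by the geodesics whose lifts join the two ideal points of a limit of pairs in $\supp K$.

\subsection{The core}

\begin{definition}
The set $\Omega$ is \emph{admissible} if it is $(\delta,8n)$-tame for some $\delta\geq100\rho$, and some equivariant contraction $K$ is supported within $\rho$ of $\Omega$.

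An operator $A$ is \emph{compatible} with $\Omega$ if there is $R$ such that $(x,p,q,y)$ is $R$-aligned whenever $(p,q)\in\supp A$ and the pairs $(x,p)$ and $(q,y)$ are within $2\rho$ of $\Omega$.

The \emph{core} $X(\Omega)$ is the set of $v\in T^1M$ such that no segment of a lift of the geodesic of $v$ is avoided by a compatible contraction.
\end{definition}

For the rest of Part~\ref{part:cores}, $\Omega$ is admissible and $K$ is as in the definition. By Lemma~\ref{lem:plus}, every operator supported within $10\rho$ of $\Omega^+$ is compatible. In particular $K$ is, so $X(\Omega)\subset Y(K)$. Conversely, contractions supported in $\Omega^+$ suffice to define the core.

\begin{lemma}\label{lem:sandwich}
Let $\Theta\supset\Omega$ be $(\delta,8n)$-tame. If $\sigma$ is avoided by a contraction $A$ compatible with $\Omega$, then an extension of $\sigma$ is avoided by a contraction supported in $\Theta^+$.
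\end{lemma}
\begin{proof}
Truncate $K$ as in \eqref{eq:trunc} and put
\[ A'=H_s+f_sH_s+f_sAf_s . \]
Then $DA'=(1-f_s)+f_s(1-f_s)+f_s^2=1$. The first two terms are supported on endpoints of short chains. An entry of the third comes from an $R$-aligned tuple $(x,p,q,y)$ in which $(x,p)$ and $(q,y)$ are within $2\rho$ of $\Omega$ and have length at least $s-2\rho$. Here $R$ is independent of $s$, so $(x,y)\in\Theta^+$ when $s$ is large. Now apply \eqref{eq:ext}.
\end{proof}

\begin{lemma}\label{lem:windows}
The core is a subflow. For each open set $N\supset X(\Omega)$ there is $L$ such that, for every lift $\tilde v$ of a vector $v\notin N$, some contraction supported in $\Omega^+$ avoids the segment of length $L$ centered at $\tilde v$.
\end{lemma}
\begin{proof}
If $v\notin X(\Omega)$, Lemma~\ref{lem:sandwich} gives a contraction supported in $\Omega^+$ that avoids a segment centered at $\tilde v$. By Lemma~\ref{lem:geom}(a), it avoids the segments of some fixed larger length centered at all vectors near $\tilde v$. So the core is closed, and the second claim follows from the compactness of $T^1M-N$.
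\end{proof}

\begin{proposition}\label{prop:inv}
If $\Omega\subset\Theta$ are admissible, then $X(\Omega)=X(\Theta)$. If $\Omega$ is admissible for two triangulations, they give the same core.
\end{proposition}
\begin{proof}
A contraction compatible with $\Theta$ is compatible with $\Omega$, so $X(\Omega)\subset X(\Theta)$. The other inclusion is Lemma~\ref{lem:sandwich}.

For two triangulations, let $\rho$ be the larger mesh. Cellular approximation gives chain maps $i,j$ between them and a homotopy $h$ with $1-ij=Dh$, all supported on pairs of length at most $10\rho$. If $A$ is a contraction for the source of $i$, supported in $\Omega^+$, then $iAj+h$ is a contraction for its target, supported within $10\rho$ of $\Omega^+$. It is therefore compatible, and \eqref{eq:ext} applies. The roles of the two triangulations are symmetric.
\end{proof}

\section{Pruning a contraction}\label{sec:pruning}

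The goal of this section is the following.

\begin{proposition}\label{prop:prune}
Let $N$ be an open neighborhood of $X(\Omega)$ and let $\eta>0$. There are an equivariant contraction $K^\sharp$ and a constant $C$ such that, for every $(x,y)\in\supp K^\sharp$, each subsegment of $[x,y]$ of length $t$ spends time at most $\eta t+C$ outside $N$.
\end{proposition}

We first combine contractions along a single geodesic, and then combine the results for different geodesics.

\subsection{Splicing}

\begin{lemma}\label{lem:splice}
Let $\Theta$ be $(\delta',m)$-tame with $\delta'\geq2\rho$. There are $c$ and $\theta_1>2c$, depending only on $\Theta$ and $\rho$, with the following property. Let $\ell\colon\R\to\tM$ be a geodesic, let $t_1<\dots<t_J$ have gaps at least $\theta_1$, and let $A_0,\dots,A_J$ be contractions supported in $\Theta$. Then there is a contraction $S$ supported in $\Theta^+$ such that, for $0<j<J$:

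If a pair in $\supp S$ passes $\ell[t_j-c,t_{j+1}+c]$, then a pair in $\supp A_j$ of length at most $t_{j+1}-t_j+c$ passes $\ell[t_j+c,t_{j+1}-c]$.
\end{lemma}
\begin{proof}
Let $\tau\colon\tM\to\R$ be the coordinate of nearest point projection to $\ell$, which is $1$-Lipschitz. Let $\chi_j$ be the diagonal operator that keeps the simplices with $\tau\geq t_j$, and set $\chi_0=1$ and $\chi_{J+1}=0$. Put $w_j=D\chi_j$. Then $w_0=w_{J+1}=0$, and otherwise $w_j$ involves only incident simplices with $|\tau-t_j|\leq\rho$. For $i\leq j$ let
\[ B_{ji}=A_jw_jA_{j-1}\cdots w_{i+1}A_i, \qquad\text{and set}\qquad S=\sum_{0\leq i\leq j\leq J}(1-\chi_{j+1})B_{ji}\chi_i . \]
An entry of $B_{ji}$ comes from a chain in $\Theta$ whose interior links have length at least $\theta_1-2\rho$. By Lemma~\ref{lem:long}, $S$ is well defined and supported in $\Theta^+$.

We have $DB_{ii}=1$. Since $w_{l+1}w_l=0$, we have $DB_{ji}=w_jB_{j-1,i}+B_{j,i+1}w_{i+1}$ for $i<j$. Applying $D$ to the $(j,i)$ summand of $S$ gives
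\[ -w_{j+1}B_{ji}\chi_i+(1-\chi_{j+1})(DB_{ji})\chi_i-(1-\chi_{j+1})B_{ji}w_i . \]
For $i<j$ the middle term equals $w_jB_{j-1,i}\chi_i+(1-\chi_{j+1})B_{j,i+1}w_{i+1}$. It cancels the first term for $(j-1,i)$ and the last term for $(j,i+1)$. What remains is $DS=\sum_j(1-\chi_{j+1})\chi_j=1$.

Suppose that $(x,y)\in\supp S$ passes $\ell[t_j-c,t_{j+1}+c]$. For large $c$ this forces $\tau(x)<t_j$ and $\tau(y)\geq t_{j+1}$, so every summand that contributes to this entry contains $w_{j+1}A_jw_j$. We get a pair $(p,q)\in\supp A_j$ such that $(x,p,q,y)$ is $R_0$-aligned, $|\tau(p)-t_j|\leq\rho$, and $|\tau(q)-t_{j+1}|\leq\rho$. The part of $[x,y]$ that projects near $[t_j,t_{j+1}]$ runs close to $\ell$. So $p$ and $q$ lie at distance bounded independently of $c$ from $\ell(t_j)$ and $\ell(t_{j+1})$. Lemma~\ref{lem:geom}(a) finishes the proof.
\end{proof}

\subsection{Gluing}
The next lemma is an explicit form of the method of acyclic carriers. An \emph{index} $\iota$ is a pair of simplices.

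\begin{lemma}\label{lem:glue}
Suppose that for each index $\iota$ we are given a contraction $K_\iota$ supported in $\Omega^{++}$, and that $K_{g\iota}=gK_\iota g^{-1}$ for $g\in\Gamma$. Then there is an equivariant contraction $K^\sharp$ with the following property. For each $\iota\in\supp K^\sharp$ there are $p<n$ and indices $\iota_0,\dots,\iota_p$ within $n\rho$ of $\iota$ such that $\iota_p\in\supp(K_{\iota_0}\cdots K_{\iota_p})$.
\end{lemma}
\begin{proof}
The set $\Omega^{++}$ is $(\delta/4,2n)$-tame, so we may multiply up to $n+1$ of the $K_\iota$. The Leibniz rule gives
\begin{equation}\label{eq:simplex}
D(K_{\iota_0}\cdots K_{\iota_p})=\sum_{i=0}^p(-1)^iK_{\iota_0}\cdots\widehat{K_{\iota_i}}\cdots K_{\iota_p}.
\end{equation}
Let $E_\iota$ be the linear map on operators that keeps the entry at $\iota$ and erases all others. For $0\leq p\leq n$ define
\begin{align*}
P_p&=\sum E_{\iota_0}DE_{\iota_1}D\cdots DE_{\iota_p}\,(K_{\iota_0}\cdots K_{\iota_p}),\\
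Q_p&=\sum E_{\iota_0}DE_{\iota_1}D\cdots DE_{\iota_p}D\,(K_{\iota_0}\cdots K_{\iota_p}),
\end{align*}
where the sums run over all sequences of indices. A term vanishes unless consecutive indices are within $\rho$ of each other, so each entry is a finite sum.

We have $Q_0=1$. Also $Q_n=0$, because a product of $n+1$ contractions has degree $n+1$. For $p\geq1$, substitute \eqref{eq:simplex} into $Q_p$ and, in the $i$th term, sum over $\iota_i$ first. The term $i=0$ gives $DP_{p-1}$. The terms with $0<i<p$ vanish since $D^2=0$. The term $i=p$ gives $(-1)^pQ_{p-1}$. Thus
\[ Q_p=DP_{p-1}+(-1)^pQ_{p-1}. \]
It follows that $1=DK^\sharp$ for a signed sum $K^\sharp$ of $P_0,\dots,P_{n-1}$. Equivariance and the claim about supports can be read off from the formula for $P_p$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:prune}}
Choose an open set $N'\supset X(\Omega)$ whose closure lies in $N$. Let $L$ be given by Lemma~\ref{lem:windows} for $N'$, and let $c,\theta_1$ be given by Lemma~\ref{lem:splice} for $\Theta=\Omega^+$. Choose $\theta\geq\theta_1$ with $2(c+L)/\theta<\min\{\eta,1\}$.

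Pick one index $\iota$ in each $\Gamma$-orbit, and a geodesic $\ell_\iota$ through its two points in order. Take $t_1,\dots,t_J$ to be consecutive multiples of $\theta$ that span the part of $\ell_\iota$ between these points. Call $j$ \emph{bad} if $\ell_\iota$ has a tangent vector outside $N'$ at some time in $[t_j+c+L,\,t_{j+1}-c-L]$. For bad $j$, let $A_j$ be a contraction supported in $\Omega^+$ that avoids $\ell_\iota[t_j+c,t_{j+1}-c]$. For all other $j$ let $A_j=K$. Let $K_\iota$ be the contraction given by Lemma~\ref{lem:splice}. Extend these choices equivariantly, using that $\Gamma$ acts freely on indices.

No pair in $\supp K_\iota$ passes $\ell_\iota[t_j-c,t_{j+1}+c]$ for a bad $j$. Therefore there is $C_1$, independent of $\iota$, such that:
\begin{equation}\label{eq:freq}
\parbox{.86\textwidth}{If a pair in $\supp K_\iota$ passes a segment of $\ell_\iota$ of length $t$ between the two points of $\iota$, then that segment spends time at most $\eta t+C_1$ outside $N'$.}
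\end{equation}

Let $K^\sharp$ be given by Lemma~\ref{lem:glue}, and let $(x,y)\in\supp K^\sharp$. There are points $x_0,\dots,x_{p+1}$, with $p<n$ and $(x_0,x_{p+1})$ within $n\rho$ of $(x,y)$, such that each $(x_i,x_{i+1})$ lies in $\supp K_\iota$ for some $\iota$ within $n\rho$ of $(x,y)$. These points are uniformly aligned by the tameness of $\Omega^{++}$. Delete from $[x,y]$ an interval of large but uniform length around the projection of each $x_i$. At most $n$ pieces remain. By Lemma~\ref{lem:geom}(a), each of them is as close as we like in $T^1\tM$ to a segment of some $\ell_\iota$ that is passed by a pair in $\supp K_\iota$. Since the closure of $N'$ lies in $N$, the proposition follows from \eqref{eq:freq}. \qed

\section{Entropy}\label{sec:entropy}

\subsection{Operators as cycles}\label{sec:dict}
Let $W=(\tM\times\tM)/\Gamma$. Projection to the first factor is a homotopy equivalence $W\to M$. Give $W$ the cells $e^*\times e'$, where $e^*$ is the cell dual to the simplex $e$. With suitable signs, the rule
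\[ A\mapsto\sum\pm A(e',e)\,e^*\times e' \]
identifies the equivariant operators of degree $j$ that are supported on pairs of bounded length with the cellular $(n+j)$-chains of $W$, and it identifies $D$ with the boundary. This is Poincar\'e duality in the first factor. The operator $1$ is an $n$-cycle near the diagonal. It projects to the sum of the top-dimensional dual cells, so it represents $[M]$.

\begin{lemma}\label{lem:essential}
The limit set of any equivariant contraction is essential.
\end{lemma}
\begin{proof}
By \eqref{eq:trunc}, $f_s$ is an $n$-cycle in $W$ homologous to $1$. Let $\mu$ be the map from the complement of the diagonal in $W$ to $T^1M$ that sends $(x,y)$ to the tangent vector of $[x,y]$ at its midpoint. Since $\pi\circ\mu$ is homotopic to the first projection, $\mu_*[f_s]$ projects to $[M]$. The cycle $f_s$ consists of pairs of length about $s$ at bounded distance from the support of the contraction. So, for large $s$, its image under $\mu$ lies in any given neighborhood of the limit set.
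\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:dim}
An essential subflow $Y$ has topological entropy $h\geq(n-1)/2$.
\end{lemma}
\begin{proof}
The group $H^n(M;k)$ injects into the cohomology of every neighborhood of $Y$, hence into $\check H^n(Y;k)$. So $Y$ has topological dimension at least $n$, and its upper box dimension is at least $n$ as well \cite{HW}.

Fix a small $\epsilon>0$. By the curvature bound, the vectors whose orbits stay $\epsilon$-close to that of $v$ during $[-T,T]$ lie within $O(e^{-T})$ of a bounded piece of the orbit of $v$. We can cover $Y$ by $e^{2T(h+o(1))}$ such sets, hence by $e^{T(2h+1+o(1))}$ balls of radius $e^{-T}$. Thus $2h+1\geq n$.
\end{proof}

\begin{proposition}\label{prop:entropy}
The core $X(\Omega)$ is nonempty and has entropy at least $(n-1)/2$.
\end{proposition}
\begin{proof}
Choose open sets $N_j\supset X(\Omega)$ whose closures decrease to $X(\Omega)$. Apply Proposition~\ref{prop:prune} with $N_j$ and $\eta=1/j$, and let $Y_j$ be the limit set of the resulting contraction. By the ergodic theorem, every invariant probability measure on $Y_j$ gives mass at least $1-1/j$ to $\overline{N_j}$. By Lemmas~\ref{lem:essential} and~\ref{lem:dim} and the variational principle, one of these measures has entropy at least $(n-1)/2-1/j$. A weak limit of such measures is supported on $X(\Omega)$. Entropy is upper semicontinuous for the geodesic flow \cite{Bowen}, so the limit has entropy at least $(n-1)/2$.
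\end{proof}

\section{Finite presentation}\label{sec:fp}

\begin{proposition}\label{prop:fp}
If $k$ is finite, then $X(\Omega)$ is finitely presented.
\end{proposition}

The proof occupies this section. Truncate $K$ as in \eqref{eq:trunc} and write $H=H_s$ and $f=f_s$. In this section, \emph{aligned} means aligned with a constant independent of $s$. We take $s$ much larger than the finitely many such constants that occur.

\subsection{Coding by paths}
A \emph{path} is a sequence of simplices $p_i$ with $f(p_{i+1},p_i)\neq0$. By Lemma~\ref{lem:long}, any four points of a path are aligned, even if a pair in $\supp H$ is added as an initial step. In particular, paths escape at a linear rate. So
\[ K_1=\sum_{i\geq0}f^iH \]
is well defined. It is supported in $\Omega^+$, and $DK_1=\sum f^i(1-f)=1$. Hence $X(\Omega)\subset Y(K_1)$, and by compactness every geodesic of the core lies at bounded distance from a bi-infinite path.

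Modulo $\Gamma$, paths are walks in a finite directed graph, and the bi-infinite ones form a shift of finite type. Each bi-infinite path follows a unique geodesic, to which its points project in increasing order and continuously in the path. This defines a map from a suspension of the shift to $T^1M$ that intertwines the flows. Let $\Sigma$ be the subshift of paths whose geodesic lies in the core. It suffices to show that $\Sigma$ is sofic, that is, defined by a set of forbidden words recognized by a finite automaton. Sofic shifts are factors of shifts of finite type \cite{LM}.

\subsection{Transfer matrices}
For a finite path $\omega=(p_0,\dots,p_l)$ with $l\geq3$, let
\begin{align*}
U^-(\omega)&=\{e : (e,p_0,p_1)\text{ is $R_1$-aligned}\},\\
U^+(\omega)&=\{e' : (p_{l-1},p_l,e')\text{ is $R_1$-aligned}\},
\end{align*}
and put $U(\omega)=U^-(\omega)\times U^+(\omega)$. The distance from a bi-infinite path to its geodesic is bounded independently of $s$. So we can choose $R_1$, independently of $s$, such that:
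\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} If $\omega$ lies in a bi-infinite path with geodesic $\ell$, then some segment of $\ell$ is passed only by those pairs of simplices that lie in $U(\omega)$.
\end{enumerate}
Since $s$ is large, Lemma~\ref{lem:geom}(b) gives:
\begin{enumerate}[label=(U\arabic*),start=2]
\item\label{U2} If $(e,e')\in U(\omega)$, then $(e,p_0,p_1,p_{l-1},p_l,e')$ is aligned.
\end{enumerate}

The entry $K_1(e',e)$ is a sum over sequences from $e$ to $e'$ that consist of one $H$-step followed by a path, each weighted by the product of its entries. Suppose $(e,e')\in U(\omega)$. Both $\omega$ and any such sequence advance along $[e,e']$ in bounded steps. So there is a radius $R_2$, which depends on $s$ but not on $\omega$, such that the sequence, after its $H$-step, visits the balls $V_j$ of radius $R_2$ about the $p_j$ at nondecreasing times.

Let $T_0$ be the time of its first such visit to $V_0$, and let $T_j$ be the first time at or after $T_{j-1}$ at which it is in $V_j$. Cutting at these times gives
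\begin{equation}\label{eq:transfer}
K_1(e',e)=\sum_{a\in V_0,\ b\in V_l}O(e',b)\,\Pi(\omega)(b,a)\,I(a,e),\qquad \Pi(\omega)=\Pi_l\cdots\Pi_1 .
\end{equation}
Here $O=\sum_i f^i$, and $I(a,e)$ is the total weight of the sequences from $e$ that stop at $a$ at time $T_0$. The entry $\Pi_j(b,a)$ is the total weight of the paths from $a\in V_{j-1}$ that stop at $b$ on first meeting $V_j$.

Use $\Gamma$ to identify each $V_j$ with the ball about a chosen representative of the orbit of $p_j$. Then $\Pi_j$ is a finite matrix that depends only on the $j$th edge of the walk. Call two finite paths \emph{similar} if their walks have the same first edge, the same last edge, and the same matrix $\Pi$. As $k$ is finite, every union of similarity classes is recognized by a finite automaton.

\subsection{Forbidden paths}
Call $\omega$ \emph{dead} if some contraction supported in $\Omega^+$ vanishes on $U(\omega)$. Proposition~\ref{prop:fp} follows from the next lemma.

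\begin{lemma}
A bi-infinite path lies outside $\Sigma$ if and only if it contains a path similar to a dead one.
\end{lemma}
\begin{proof}
Let $\ell$ be the geodesic of the bi-infinite path. If $\ell$ is not in the core, a contraction supported in $\Omega^+$ avoids one of its segments. By \ref{U2} and Lemma~\ref{lem:geom}(a), any subpath reaching far enough beyond both ends of that segment is dead.

Conversely, let the subpath $\omega'=(p'_0,\dots,p'_{l'})$ be similar to a dead path $\omega=(p_0,\dots,p_l)$. Let $A$ be a contraction, supported in $\Omega^+$, that vanishes on $U(\omega)$. Let $g_-,g_+\in\Gamma$ carry the first and last steps of $\omega$ to those of $\omega'$. Then $U^\pm(\omega')=g_\pm U^\pm(\omega)$, and \eqref{eq:transfer} gives
\[ K_1(g_+e',g_-e)=K_1(e',e)\qquad\text{for }(e,e')\in U(\omega). \]
Let $B$ be obtained from $AK_1$ by keeping only the entries within $\rho$ of $U(\omega)$. Since $D(AK_1)=K_1-A$, we have $DB=K_1$ on $U(\omega)$. Therefore
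\[ A'=K_1-D(g_+Bg_-^{-1}) \]
is a contraction that vanishes on $U(\omega')$. By \ref{U1} it avoids a segment of $\ell$.

It remains to check that $A'$ is compatible. Let $(p,q)$ lie in the support of $D(g_+Bg_-^{-1})$, and let $(x,p)$ and $(q,y)$ be within $2\rho$ of $\Omega$. Then $(p,q)$ is within $\rho$ of $(g_-e,g_+e')$ for some $(e,e')\in\supp B$. The pair $(e,e')$ is spanned by two links of $\Omega^+$, so $(g_-^{-1}x,e,e')$ is aligned by Lemma~\ref{lem:plus}. With \ref{U2}, this shows that $(g_-^{-1}x,e,p_0,p_1)$ is aligned, and hence so is $(x,p,p_0',p_1')$. In the same way $(p'_{l'-1},p'_{l'},q,y)$ is aligned. Lemma~\ref{lem:geom}(b) joins these two tuples to $(p_0',p_1',p'_{l'-1},p'_{l'})$. So $(x,p,q,y)$ is aligned, as required.
\end{proof}

\part{Flows and essential subflows}\label{part:apps}

\section{The core of a quasigeodesic flow}

\subsection{From flows to contractions}
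For a flow $\Phi$ on $M$, write $x\cdot t$ for the lifted flow and set
\[ \Omega_\Phi=\{(x,x\cdot t) : x\in\tM,\ t\geq0\}. \]
We topologize flows by uniform convergence on $M\times[0,1]$.

\begin{lemma}\label{lem:flow}
Let $\Phi$ be quasigeodesic. There are $\delta>0$ and a neighborhood $\mathcal U$ of $\Phi$ such that $\bigcup_{\Phi'\in\mathcal U}\Omega_{\Phi'}$ is $(\delta,8n)$-tame. If $\rho\leq\delta/100$, then this union and each $\Omega_{\Phi'}$ are admissible.
\end{lemma}
\begin{proof}
Fix a large $T$. If $\delta$ and $\mathcal U$ are small, then a $\delta$-chain of at most $8n$ orbit segments of flows in $\mathcal U$ stays within distance $1$ of a $\Phi$-orbit during each time interval of length $T$. By the local-to-global principle for quasigeodesics \cite{CDP}, it is a uniform quasigeodesic. The Morse lemma gives tameness.

View $\Phi'\in\mathcal U$ as a map $M\times[0,\infty)\to M$, where the domain has the cells $e\times\{j\}$ and $e\times[j,j+1]$. Homotope it to a cellular map relative to $M\times\{0\}$, keeping each image point in the smallest closed simplex that contains it. Let $Ke$ be the lifted image of $e\times[0,\infty)$. This chain is locally finite because orbits escape uniformly. With the usual signs for prisms, $K$ is an equivariant contraction, and it is supported within $\rho$ of $\Omega_{\Phi'}$.
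\end{proof}

We define $X(\Phi)=X(\Omega_\Phi)$. By Proposition~\ref{prop:inv}, all sufficiently fine triangulations give the same set.

The endpoints of a lifted orbit vary continuously, since the quasigeodesic constants are uniform. Send each point to the tangent vector at its nearest point on the geodesic with the same endpoints as its orbit. This defines a continuous \emph{comparison map} $G\colon M\to T^1M$, as in \cite[\S10]{FL}. It carries orbits onto orbits, its image is $Y_\Phi$, and $\pi\circ G$ is homotopic to the identity. In particular $Y_\Phi$ is essential.

Orbit segments whose endpoints converge to distinct ideal points all meet a compact set, so they subconverge to an orbit joining those points. Hence the contraction above has $Y(K)\subset Y_\Phi$, and
\begin{equation}\label{eq:shadow}
X(\Phi)\subset Y_\Phi .
\end{equation}

\subsection{Pseudo-Anosov flows cannot be pruned}

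\begin{proposition}\label{prop:pA}
If $\Psi$ is a quasigeodesic pseudo-Anosov flow on a closed hyperbolic $3$-manifold, then $X(\Psi)=Y_\Psi$ over every field.
\end{proposition}
\begin{proof}
The flow is transitive (see \cite[\S8.2]{FL}), so its regular closed orbits are dense. It suffices to show that their geodesics lie in the core. Let $\gamma$ be a lift of such an orbit, running from the ideal point $z^-$ to $z^+$, and let $g\in\Gamma$ translate it forward and preserve its half-leaves.

The orbits from $z^-$ to $z^+$ form a compact subset of the flowspace, whereas half-leaves are properly embedded in it. So there is a compact arc $\alpha$ in the weak unstable leaf of $\gamma$, transverse to the flow and crossing $\gamma$, whose endpoints do not flow to $z^+$. Let $\mathcal A$ be the strip formed by the forward orbits of $\alpha$. Similarly, let $\beta$ be a transverse arc across $\gamma$ in its weak stable leaf whose endpoints do not flow backward to $z^-$. Let $\mathcal B$ be the line formed by $\beta$ and the backward orbits of its two endpoints.

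The closure of $\partial\mathcal A$ misses $z^+$, so $g^{-j}\partial\mathcal A$ converges to $z^-$ as $j\to\infty$. Likewise $g^j\mathcal B$ converges to $z^+$. The two weak leaves meet only in $\gamma$. So for large $j$ the line $g^j\mathcal B$ meets the strip $g^{-j}\mathcal A$ in exactly one point, where it crosses.

Approximate this strip by a locally finite simplicial $2$-chain $a$. Approximate the line by a cycle in the dual $1$-skeleton, which we view as a $2$-cocycle $b$. Both approximations move points by at most $2\rho$. Wherever the strip and the line come within $\delta/2$ of each other there is a chain from $g^{-j}\alpha$ to $g^j\beta$. By tameness this happens only in a compact set. Since the boundary of the strip is far from the line, $\langle b,a\rangle=\pm1$.

Let $A$ be any contraction supported in $\Omega^+$. The chain $a'=A\partial a-a$ is a cycle, so $a'=\partial Aa'$, and $\langle b,a'\rangle=0$. All sums here are finite: their terms come from $\delta/2$-chains in $\Omega^+$, with at most four links, whose endpoints lie in compact sets. Hence $\langle b,A\partial a\rangle=\pm1$. So $\supp A$ contains a pair with one point near $g^{-j}\partial\mathcal A$ and the other near $g^j\mathcal B$. Letting $j\to\infty$, we see that $A$ avoids no segment of the geodesic from $z^-$ to $z^+$.
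\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=\F_2$, or any other fixed finite field. Item (1) is Propositions~\ref{prop:entropy} and~\ref{prop:fp}. Put $M_X=G^{-1}(X(\Phi))$. This set is closed and invariant, and $G$ maps it onto $X(\Phi)$ by \eqref{eq:shadow}. This gives (2) and (3).

By Lemma~\ref{lem:flow} and Proposition~\ref{prop:inv}, all flows in a neighborhood of $\Phi$ have the same core. So the core is constant along paths of quasigeodesic flows. The last assertion is Proposition~\ref{prop:pA}.
\end{proof}

\section{The core of an essential one-way subflow}

\subsection{Ascending sets}
Let $u$ be a smooth function on $T^1M$ with $u(-v)=-u(v)$, and put $\varphi(x,y)=\int_{[x,y]}u$. Fix $o\in\tM$ and let $h(x)=\varphi(o,x)$. The sides of a geodesic triangle converge exponentially in pairs away from its center. So, as in Barge--Ghys \cite{BG},
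\[ |h(y)-h(x)-\varphi(x,y)| \]
is bounded. In particular $g\mapsto h(go)$ is a quasimorphism.

For $a>0$ and $b\geq0$, let $\Omega_u(a,b)$ be the set of pairs $(x,y)$ such that $\varphi(p,q)\geq a\,d(p,q)-b$ for every subsegment $[p,q]$ of $[x,y]$. A set of pairs is \emph{$u$-ascending} if it lies in some $\Omega_u(a,b)$.

Suppose that a unit speed curve $\gamma$ satisfies
\begin{equation}\label{eq:asc}
h(\gamma(t))-h(\gamma(t'))\geq a(t-t')-b\qquad\text{for }t'\leq t.
\end{equation}
Since $h$ is coarsely Lipschitz, $\gamma$ is a uniform quasigeodesic. By the Morse lemma its endpoints lie in $\Omega_u(a,b')$, where $b'$ depends only on $u,a,b$. Apply this to piecewise geodesic curves with boundedly many pieces. It shows that $\Omega_u(a,b)$ is $(\delta,m)$-tame for all $\delta$ and $m$, and that its bounded neighborhoods are ascending.

Suppose now that some equivariant contraction has $u$-ascending support. Then all sufficiently large sets $\Omega_u(a,b)$ are admissible. By Proposition~\ref{prop:inv} they have a common core, which we call $X_u$. It is also the core of any other admissible $u$-ascending set.

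\subsection{From cycles to contractions}
If $Y$ is a one-way subflow, we can choose $u$ to be positive on $Y$.

\begin{lemma}\label{lem:cycle}
Let $Y$ be an essential subflow on which $u$ is positive. Then some equivariant contraction has $u$-ascending support, and $X_u\subset Y$.
\end{lemma}
\begin{proof}
Let $v\notin Y$. Choose $a>0$ and an open set $N\supset Y$ with $u\geq a$ on $N$ and $v\notin\overline N$. For $T>0$ let $U$ be the set of vectors whose orbits stay in $N$ during $[0,T]$. This is a neighborhood of $Y$, so it contains a singular $n$-cycle $z$ that projects to $[M]$.

Define $F_t\colon U\to W$ by $F_t(w)=(\pi\tilde w,\pi g_t\tilde w)$. A metric neighborhood of the diagonal in $W$ deformation retracts to the diagonal. So $F_0z$ and the cycle $1$ of \S\ref{sec:dict} are homologous in such a neighborhood, of size independent of $T$. Apply cellular approximation to the homotopy from $F_0z$ to $F_Tz$. This yields equivariant operators $H$ and $f$, supported on pairs of bounded length, with $1-f=DH$. Up to errors bounded independently of $T$, the operator $f$ is supported on $F_T(U)$, and $H$ is supported on the union of the diagonal and the sets $F_t(U)$ for $0\leq t\leq T$.

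Thus both supports lie in some $\Omega_u(a,b)$ with $b$ independent of $T$. When $T$ is large, each step of $f$ raises $h$ by much more than $b$. So a curve made of one $H$-step and any number of $f$-steps satisfies \eqref{eq:asc} with slope $a/2$ and a uniform additive constant. It follows that
\[ K_T=\sum_{i\geq0}f^iH \]
is an equivariant contraction, supported in a set $\Theta=\Omega_u(a/2,b')$ that does not depend on $T$.

Let $\ell$ be the geodesic with $\ell'(0)=\tilde v$, and let $c$ be the constant of Lemma~\ref{lem:splice} for $\Theta$. Since $v\notin\overline N$, Lemma~\ref{lem:geom}(a) gives a large $L$, independent of $T$, such that $H$ avoids $\ell[-L+c,L-c]$. Choose $T$ so large that every entry of $K_T-H$ has length greater than $2L+c$. Apply Lemma~\ref{lem:splice} with $t_1=-L$, $t_2=L$, and $A_0=A_1=A_2=K_T$. The resulting contraction is supported in $\Theta^+$ and avoids $\ell[-L-c,L+c]$. So $v\notin X_u$.
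\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}, (1) and (2)]
Let $Y,Y'$ be essential and one-way. Choose $u$ positive on $Y$ and $u'$ positive on $Y'$. Suppose that $X_u$ misses $-X_{u'}$. Then $X_u\cup X_{u'}$ is one-way, so some smooth odd function $u''$ is positive on it.

Choose a neighborhood $N$ of $X_u$ on which $u$ and $u''$ have a positive lower bound. For small $\eta$, the contraction $K^\sharp$ of Proposition~\ref{prop:prune} has support that is ascending for both $u$ and $u''$. This support, together with the diagonal, is an admissible set, and its core equals both $X_u$ and $X_{u''}$. In the same way $X_{u'}=X_{u''}$. So $X_u=X_{u'}$.

Taking $Y'=Y$ shows that $X(Y)=X_u$ does not depend on $u$. The general case is (2). Item (1) is Propositions~\ref{prop:entropy} and~\ref{prop:fp}.
\end{proof}

\subsection{Dimension three}
An unbounded quasimorphism is \emph{uniform} if its coarse level sets are coarsely connected \cite{CL1}. It is \emph{adapted} to a flow if it restricts to an increasing quasi-isometry to $\R$ along the lifted orbits. We use the following result, stated in the introduction of \cite{CL2} as the $G$-Equivalence Theorem and the discussion after it.

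\begin{theorem}[Calegari--Loukidou]\label{thm:CL}
Let $M$ be a closed hyperbolic $3$-manifold. Every uniform quasimorphism of $\pi_1(M)$ is adapted to a pseudo-Anosov flow without perfect fits, and every such flow has an adapted quasimorphism.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sets}(3)]
Let $u$ be positive on $Y$. The quasimorphism $g\mapsto h(go)$ is unbounded. We show that it is uniform.

Let $x,y$ be vertices at which $h$ is within $B$ of some level $t$, and let $\zeta$ be an edge path from $x$ to $y$. Take $f$ and $H$ as in Lemma~\ref{lem:cycle}. The finite chain
\[ \zeta_+=f^j\zeta+\sum_{i<j}f^iH\partial\zeta \]
has boundary $y-x$. For large $j$ it is supported in $\{h\geq t-B-C\}$, with $C$ independent of $x,y,t$. The subflow $-Y$ is also essential, and $-u$ is positive on it. So there is likewise a chain $\zeta_-$ in $\{h\leq t+B+C\}$ with boundary $y-x$.

Write $\zeta_+-\zeta_-=\partial(\xi_++\xi_-)$, where the simplices of $\xi_+$ have $h\geq t$ and those of $\xi_-$ have $h<t$. Then
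\[ \zeta_+-\partial\xi_+=\zeta_-+\partial\xi_- \]
has boundary $y-x$, and $|h-t|$ is uniformly bounded on its support. This support contains an edge path from $x$ to $y$. Every point of $\tM$ is at bounded distance from a lifted geodesic of $Y$, along which $h$ increases linearly. So the edge path stays at bounded distance from the level set $\{h=t\}$. This proves uniformity.

By Theorem~\ref{thm:CL}, $h$ increases linearly along the orbits of a pseudo-Anosov flow $\Psi$ without perfect fits, with uniform constants since $M$ is compact. As for \eqref{eq:asc}, $\Psi$ is quasigeodesic and $\Omega_\Psi$ is $u$-ascending. By Proposition~\ref{prop:pA},
\[ X(Y)=X_u=X(\Psi)=Y_\Psi . \]

Conversely, let $\Psi$ be any pseudo-Anosov flow without perfect fits. An adapted quasimorphism shows that $\Psi$ is quasigeodesic and that $Y_\Psi$ is one-way, and $Y_\Psi$ is essential. If $u$ is positive on $Y_\Psi$, then $\Omega_\Psi$ is $u$-ascending, so $X(Y_\Psi)=X(\Psi)=Y_\Psi$. By (2), every essential subflow of $Y_\Psi$ has this same core, and so equals $Y_\Psi$. Thus each $Y_\Psi$ is minimal. We have seen that every essential one-way subflow contains one of them, so there are no other minimal ones.
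\end{proof}

\begin{remark}\label{rem:FL}
Let $\Phi$ be a quasigeodesic flow on a closed hyperbolic $3$-manifold, and let $\Psi$ be the pseudo-Anosov flow constructed from it in \cite{FL}, so that $Y_\Psi\subset Y_\Phi$. Suppose that $Y_\Phi$ is one-way, and choose $u$ positive on it. Then $\Omega_\Phi$ and $\Omega_\Psi$ are both $u$-ascending. Hence $X(\Phi)=X(\Psi)=Y_\Psi$.
\end{remark}

\subsection{Odd dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
The group $\pi_1(M)$ is virtually RFRS and its $\ell^2$-Betti numbers vanish. By Fisher's theorem \cite{Fisher} (see Proposition~7.7 there, due to Llosa Isenrich, Martelli and Py), a finite-index subgroup maps onto $\Z$ with kernel of type $FP(\Q)$. Replace $M$ by the corresponding cover. Represent the homomorphism by a closed $1$-form $u$, viewed as an odd function on $T^1M$.

By Sikorav's criterion \cite{Sikorav,Fisher}, the Novikov homology of this class with rational coefficients vanishes. So the chain complex of $\tM$ is contractible over the Novikov ring, which consists of the series along which $h\to+\infty$. Truncate a contraction at a high level. This gives an equivariant operator $H$, supported on pairs of bounded length, such that every entry of $f=1-DH$ raises $h$ by at least $1$.

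The operator $H$ has only finitely many distinct entries, so we can reduce it modulo any large prime $p$. Then $K=\sum_i f^iH$ is an equivariant contraction over $\F_p$, and its support is $u$-ascending by \eqref{eq:asc}. Its limit set is therefore one-way, and it is essential by Lemma~\ref{lem:essential}.

Finally, closed arithmetic hyperbolic manifolds of simplest type exist in every dimension and are virtually special \cite{BHW}. The last assertion now follows from Theorem~\ref{thm:sets}.
\end{proof}

\end{document}
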